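\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rhat}{\widehat{\mathbb R}}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\J}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\term}[1]{\textbf{\textit{#1}}}

\title{\bf Thurston's Theorem for Real Rational Maps\\ without Critical Finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

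\begin{document}
\maketitle

\begin{abstract}
We extend Thurston's characterization of rational maps to real maps of any
degree whose critical orbits are real, but may be infinite and may accumulate
anywhere on the circle. (Real critical points are assumed to be turning
points.) An expansive combinatorics is realized if and only if a certain
eigenvalue is less than one, with the usual exception of the orbifold
$(2,2,2,2)$. In degree two the criterion reduces to a Levy condition, and every
expansive unimodal combinatorics is realized.
\end{abstract}

\section{Introduction.}

This paper will determine which arrangements of real critical orbits occur for
rational maps. The degree is arbitrary, and the orbits need not be finite: they
may accumulate on a Cantor set, or fill an interval.

Bonifant, Milnor and Sutherland \cite{BMS} treat finite orbits in degree two.
They find that many arrangements are obstructed, and note that they have no
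general way of recognizing these. In principle, finite orbits are covered by
Thurston's theorem \cite{DH}. The problem of doing without finiteness was raised
by Milnor \cite{M1}. The theorem has since been extended to orbits which
converge to attracting or parabolic cycles \cite{CT1,CT2,ZJ}, and to certain
maps with Siegel disks \cite{Z}. There the obstructing multicurves avoid the
closure of the postcritical set. For a real map, the complement of this closure
may contain no essential curve at all. On the real side, polynomials are known
to realize infinite kneading data \cite[Ch.~II]{MvS}, but for them the
obstructions studied here do not arise. Recent results on real entire maps
\cite{vS} and on circle maps \cite{FMSV} concern finite marked sets.

Section~\ref{s2} defines combinatorics with a countable marked set, and shows
that expansiveness prevents marked arcs from shrinking.

Section~\ref{s3} attaches an eigenvalue $\lambda$ to such combinatorics, by
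pulling back curves which cross the real line twice. It states the main result,
Theorem~\ref{T-main}: \emph{apart from the orbifold $(2,2,2,2)$, an expansive
combinatorics is realized by a rational map if and only if $\lambda<1$.} For
finite orbits, in any degree, this is a test on a single explicit matrix.

Section~\ref{s4} proves that $\lambda<1$ is sufficient, using a damped form of
the Thurston algorithm.

Sections~\ref{s5} and \ref{s6} prove that it is necessary. The second of these
deals with the borderline case, which leads to the exceptional orbifold.

Section~\ref{s7} specializes to degree two. It extends the Levy cycle theorem of
Rees, Shishikura and Tan Lei to infinite real orbits. One consequence is the
conjecture of \cite{BMS} that unimodal combinatorics is never obstructed.

\section{Combinatorics}\label{s2}

Write $\Rhat=\R\cup\{\infty\}$. A homeomorphism of the sphere is
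\term{symmetric} if it preserves orientation, commutes with complex
conjugation, and preserves the upper half-plane.

\begin{definition}
Let $F$ be an orientation preserving branched covering of $\Chat$, of degree
$d\ge2$, which commutes with complex conjugation. Assume that the set $V$ of
critical values lies in $\Rhat$, and that every real critical point has even
local degree. (Non-real critical points are allowed.) Let $X\subset\Rhat$ be a
finite or countable set with at least three points, which contains $V$ and the
real critical points, and satisfies $F(X)\subset X$. The pair $(F,X)$ is called
a \term{combinatorics}.

It is \term{realized} by a rational map $R$ if there is an injection
$x:X\to\Rhat$ with the following property. For each finite $Y\subset X$ there
are symmetric homeomorphisms $\varphi$ and $\psi$, both equal to $x$ on $Y$,
with $\varphi\circ F=R\circ\psi$.
\end{definition}

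Thus $x$ preserves cyclic order, and $R\circ x=x\circ F$. Two symmetric
homeomorphisms which agree on a finite real set are isotopic relative to that
set. Hence for finite $X$ this is Thurston equivalence, and in degree two it is
the notion used in \cite{BMS}.

A \term{marked arc} is a closed arc of $\Rhat$ with two distinct endpoints in
$X$. Its image is either a marked arc or the whole circle. The combinatorics is
\term{expansive} if every marked arc has a forward image $F^n(J)$, $n\ge0$,
containing a critical point. \emph{We assume this from now on.} In particular
$F$ has turning points on $\Rhat$, and hence at least two. They divide the
circle into \term{laps}.

\begin{lem}\label{L-attr}
No point of $X$ has an infinite orbit which converges to a periodic orbit.
\end{lem}

\begin{proof}
Otherwise some iterate $g$ has an infinite orbit $e_0,e_1,\ldots$ in $X$
converging to a fixed point $z$. Near $z$, the map $g$ carries each side of $z$
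monotonically into a single side. So for large $i$ the points $e_i$ and
$e_{i+2}$ lie on the same side, and the short arc between them contains no
critical point of $g$. It maps onto the arc between $e_{i+1}$ and $e_{i+3}$.
This contradicts expansiveness.
\end{proof}

\begin{rem}
For a rational map the converse also holds. Analytic maps have no wandering
intervals \cite[Ch.~IV]{MvS}, so the endpoints of a non-expansive marked arc
converge to cycles. If both have finite orbits, then some image of the arc is
periodic and contains a non-repelling cycle, which attracts an infinite critical
orbit. Thus expansiveness excludes only attracted orbits. It puts no restriction
on recurrence.
\end{rem}

\begin{definition}
A finite collection $\J$ of marked arcs is a \term{closed family} if
\begin{enumerate}
\item[(i)] it contains the arcs into which $V$ divides the circle, and
\item[(ii)] the image of each member contains a member.
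\end{enumerate}
\end{definition}

The union of two closed families is closed.

\begin{lem}\label{L-closed}
Every marked arc belongs to some closed family.
\end{lem}

\begin{proof}
Call a marked arc \emph{tame} if it belongs to a finite collection satisfying
(ii). It is enough to show that all marked arcs are tame. Note that $J$ is tame
if some $F^n(J)$, $n\ge1$, contains either $J$ itself or a tame arc.

Suppose that $J$ is not tame. If one of its images contains a lap, replace $J$
by this lap, which is not tame either. No lap can occur twice in this process.
So we may assume that each $J_n=F^n(J)$, $n\ge1$, contains at most one critical
point. Some critical point $c$ lies in infinitely many $J_n$. For these $n$ the
arcs $J_{n+1}$ all start at $F(c)$ and run in the same direction, so any two are
nested. Since none is tame, we obtain a non-tame arc $K_0$ and an iterate $g$
such that the arcs $K_i=g^i(K_0)$ decrease strictly.

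Let $K=\bigcap K_i$, so that $g(K)=K$. For large $i$ the set
$K_i\smallsetminus K$ contains no critical point of $g$. Hence each endpoint of
$K_{i+1}$ outside $K$ is the image of an endpoint of $K_i$ outside $K$. Every
$K_i$ has one or two such endpoints, so some $g$-orbit consists entirely of
them. This orbit lies in $X$, is infinite, and accumulates only on the endpoints
of $K$. It therefore converges to a cycle, contradicting Lemma~\ref{L-attr}.
\end{proof}

\section{The Thurston Eigenvalue}\label{s3}

A \term{real curve} is a Jordan curve, invariant under conjugation, which meets
$\Rhat$ in exactly two points, neither of them in $X$. These two points may well
be accumulation points of $X$. The two complementary disks are its \term{sides}.
If $\gamma$ is a real curve, then each component $\gamma'$ of $F^{-n}(\gamma)$
covers $\gamma$ with some degree $\deg\gamma'$. If $\gamma'$ meets $\Rhat$, it
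is again a real curve.

Fix a closed family $\J$. Let $\cC=\cC(\J)$ be the set of real curves having a
member of $\J$ in each side.

\begin{lem}\label{L-inv}
If a component $\gamma'$ of $F^{-1}(\gamma)$ belongs to $\cC$, then so does the
real curve $\gamma$.
\end{lem}

\begin{proof}
Let $D$ be a side of $\gamma$. If it contains two critical values, then it
contains a member by (i). Otherwise the components of $F^{-1}(D)$ are disks, and
one of them is a side of $\gamma'$. This side contains a member, so $D$ contains
one by (ii).
\end{proof}

\begin{definition}
Put
$$a_n~=~\sup_\gamma~\sum_{\gamma'}\frac1{\deg\gamma'}~,$$
where $\gamma$ ranges over real curves, and $\gamma'$ over those components of
$F^{-n}(\gamma)$ which belong to $\cC$. By Lemma~\ref{L-inv} we have
$a_{m+n}\le a_ma_n$. The \term{Thurston eigenvalue} is
$$\lambda(\J)~=~\lim a_n^{1/n}~=~\inf a_n^{1/n}~.$$
\end{definition}

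Thus $\lambda(\J)<1$ if and only if $a_n<1$ for some $n$, and then $a_n\to0$.

Each $a_n$ is given by a finite computation. Let $S\supset V$ be the set of
endpoints of members of $\J$, and let
$$Y_n~=~S\cup F(S)\cup\cdots\cup F^n(S)~.$$
An isotopy of $\gamma$ avoiding $Y_n$ lifts to an isotopy of $F^{-n}(\gamma)$
avoiding $S$. So the sum above depends only on the way $\gamma$ partitions
$Y_n$. A partition of a finite set $Y\subset X$ by a real curve, with at least
two points in each side, will be called a \term{split} of $Y$.

Call a component $\gamma'$ of $F^{-n}(\gamma)$ \term{disk-like} if it has a side
$D$ such that $F^i(D)$ is a side of $F^i(\gamma')$ for all $i\le n$.

\begin{lem}\label{L-disk}
There are numbers $b_n$, tending to zero exponentially, such that for every real
curve $\gamma$ the sum of $1/\deg\gamma'$ over the disk-like components
$\gamma'\in\cC$ of $F^{-n}(\gamma)$ is at most $b_n$.
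\end{lem}

\begin{proof}
Choose $r$ so that for each member $J$, one of $J,\ldots,F^{r-1}(J)$ contains a
critical point. The side $D$ contains a member. By (ii), among any $r$
consecutive disks $F^i(D)$ there is one containing a critical point. Hence
$\deg\gamma'\ge2^{\lfloor n/r\rfloor}$. Moreover $D$ is determined by this
member together with the side $F^n(D)$ of $\gamma$. So we can take
$b_n=2|\J|\,2^{-\lfloor n/r\rfloor}$.
\end{proof}

\begin{lem}\label{L-indep}
If $\lambda(\J)<1$ for one closed family, then the same holds for every closed
family.
\end{lem}

\begin{proof}
Enlarging the family can only increase $\lambda$. So it suffices to consider
$\J'\supset\J$, with associated $\cC'$, $a'_n$, $b'_n$. Let $\gamma_0\in\cC'$ be
a component of $F^{-n}(\gamma)$, and let $\gamma_j=F^j(\gamma_0)$. Suppose that
$\gamma_j\notin\cC$. Then a side of $\gamma_j$ contains no member of $\J$. As in
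Lemma~\ref{L-inv}, it pulls back to a side of $\gamma_{j-1}$ with the same
property, and so on. Hence $\gamma_0$ is a disk-like component of
$F^{-j}(\gamma_j)$. Sorting according to the last such $j$, we get
$$a'_n~\le~a_n+b'_n+d\sum_{j<n}b'_j\,a_{n-j-1}~\longrightarrow~0~.\qedhere$$
\end{proof}

We can therefore write simply $\lambda<1$. Here is the main result.

\begin{theo}\label{T-main}
Let $(F,X)$ be an expansive combinatorics, finite or infinite, of any degree. If
$\lambda<1$, then $(F,X)$ is realized by a rational map. Conversely, if $(F,X)$
is realized, then $\lambda<1$, unless $F$ is critically finite with orbifold of
type $(2,2,2,2)$.
\end{theo}

The proof occupies the next three sections. In the following two corollaries we
assume that $F$ is not of the exceptional type.

\begin{coro}
Realizability is always witnessed by finitely many points. That is, if $(F,X)$
is realized, then there is a finite set $Y\subset X$ with the following
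property. Every expansive combinatorics $(F\circ g,\,X')$, where $X'\supset Y$
and $g$ is a symmetric homeomorphism fixing $Y$ pointwise, is also realized.
\end{coro}

\begin{proof}
Choose $n$ with $a_n<1$, and let $Y=Y_n$. Then $\J$ is closed for $F\circ g$,
with the same $a_n$.
\end{proof}

\begin{coro}
Suppose that $X$ has $N<\infty$ points. Let $W$ be the matrix, indexed by the
$N(N-3)/2$ splits of $X$, whose entry $W_{s,s'}$ is the sum of $1/\deg$ over the
preimages inducing $s'$ of a curve inducing $s$. Then $(F,X)$ is realized if and
only if $I-W$ has an inverse with non-negative entries.
\end{coro}

\begin{proof}
Let $\J$ consist of all marked arcs. Then $a_n$ is the largest row sum of $W^n$.
So $\lambda$ is the spectral radius of the non-negative matrix $W$.
\end{proof}

This test takes time polynomial in $N$ and $d$, and involves no search through
multicurves. The finite case can also be deduced from Thurston's theorem, which
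we do not use.

\begin{ex}
The exceptional combinatorics $(\!(1,3,4,3,1,0)\!)$ of \cite{BMS} shows that the
exception is needed. Number the marked points $x_0,\ldots,x_5$. A curve around
$[x_0,x_1]$ has one preimage, of degree two, around $[x_1,x_3]$. This in turn
has two preimages of degree one, around $[x_0,x_1]$ and $[x_3,x_4]$. These two
partition the postcritical set in the same way. Thus $\lambda\ge1$, although the
combinatorics is realized.
\end{ex}

\begin{rem}
Theorem~\ref{T-main} concerns existence only. We prove nothing here about
uniqueness for infinite $X$, or about convergence of the undamped algorithm.
Uniqueness is a rigidity question; compare Clark and van Strien \cite{CvS}, and
Shen \cite{Sh}.
\end{rem}

\section{The Damped Algorithm}\label{s4}

This section proves the first half of Theorem~\ref{T-main}. The use of a fixed
point theorem for the real pullback map goes back to de Melo and van Strien
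\cite[\S II.4]{MvS}.

\subsection*{The pullback map.}
Identify $\Rhat$ with $\R/\Z$ by $t\mapsto\tan\pi t$. After a conjugation we may
assume that $X$ contains the three points $0,\,1/3,\,2/3$. A
\term{configuration} is a strictly increasing map $x:X\to[0,1)$ which fixes
these three points. Let $x^0$ be the inclusion.

Given a configuration $x$ and a finite $Y\subset X$ containing the three points,
choose a symmetric homeomorphism $\varphi$ equal to $x$ on $V\cup F(Y)$. By
uniformization there is a unique symmetric homeomorphism $\psi$ fixing the three
points such that $R_x=\varphi\circ F\circ\psi^{-1}$ is rational. Since isotopies
lift, $R_x$ and $\psi|_Y$ do not depend on the choice of $\varphi$. The maps
$\psi|_Y$ fit together to form a configuration $Tx$. Each coordinate of $Tx$
depends continuously on finitely many coordinates of $x$. If $Tx=x$, then $R_x$
realizes $(F,X)$.

Let $\mathcal K\subset[0,1]^X$ be the compact convex set of weakly increasing
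maps which fix the three points. Let $0<\eps\le1/2$. If $y\in\mathcal K$, then
$(1-\eps)y+\eps x^0$ is a configuration. The Schauder--Tychonoff theorem,
applied to $y\mapsto T\big((1-\eps)y+\eps x^0\big)$, gives a configuration
$x=x_\eps$ with
\begin{equation}\label{E-damp}
x~=~(1-\eps)\,Tx+\eps\,x^0~.
\end{equation}
We must prevent $x_\eps$ from collapsing as $\eps\to0$.

\subsection*{Moduli.}
By a \term{pair} $Q=(J,J')$ we mean two disjoint marked arcs. A split of a
finite set is identified with the pair of arcs spanned by its two parts. Let
$m_x(Q)$ be the modulus of the annulus obtained by removing the two
corresponding arcs from the sphere, in the configuration $x$. (The modulus of
$(\R/\Z)\times(0,m)$ is $m$.) By Teichm\"uller's theorem \cite[Ch.~4]{A}, no
annulus separating the endpoints of one arc from those of the other has larger
modulus. Furthermore
\begin{equation}\label{E-mod}
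2\pi\,m_x(Q)~=~\log(1+\mu/\alpha)+\log(1+\mu/\beta)+O(1)~,
\end{equation}
where $\alpha,\beta$ are the lengths of the two arcs in $\R/\Z$, and $\mu$ is
the length of the shorter gap between them. Indeed the cross-ratio
$$\chi~=~\frac{\sin\pi(\alpha+\mu)}{\sin\pi\alpha}\cdot
\frac{\sin\pi(\beta+\mu)}{\sin\pi\beta}$$
satisfies $\log\chi\le2\pi m_x(Q)\le\log16\chi$. To obtain \eqref{E-mod}, note
that $\sin\pi t$ is comparable to $t(1-t)$, and that
$1-\alpha-\mu\ge(1-\alpha)/2$, with a similar inequality for $\beta$.

Constants in this section may depend on the finite sets involved, but not on $x$
or $\eps$.

\begin{lem}\label{L-damp}
If $x$ satisfies \eqref{E-damp}, then $m_x(Q)\le m_{Tx}(Q)+C$.
\end{lem}

\begin{proof}
Write $y=Tx$. Then $\mu_x\le\mu_y+\eps$ and
$\alpha_x\ge\max(\alpha_y/2,\ \eps\alpha_{x^0})$. Hence
$\mu_x/\alpha_x\le2\mu_y/\alpha_y+1/\alpha_{x^0}$. The same holds for $\beta$,
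and we apply \eqref{E-mod}.
\end{proof}

Let $Q$ have its endpoints in $Y_j$, and let $s$ be a split of $Y_{j+n}$, induced
by a real curve $\gamma$. Define $w_n(s,Q)$ to be the sum of $1/\deg$ over those
components of $F^{-n}(\gamma)$ which separate the two arcs of $Q$. The next
lemma is a real form of \cite[Theorem~7.1]{DH}.

\begin{lem}\label{L-DH}
Let $x$ be any configuration, and let $Q$ have its endpoints in $Y_j$. With $s$
ranging over the splits of $Y_{j+1}$, we have
\begin{align}
m_{Tx}(Q)~&\le~\sum_s w_1(s,Q)\,m_x(s)+C~,\label{E-pull}\\
m_x(Q)~&=\sum_{s\ {\rm separating}\ Q}m_x(s)+O(1)~.\label{E-add}
\end{align}
The second formula holds also with any $Y_n$, $n\ge j$, in place of $Y_{j+1}$.
\end{lem}

\begin{proof}
Put $Y=Y_{j+1}$, and give $\Chat\smallsetminus x(Y)$ its hyperbolic metric. We
use the collar theorem (see \cite[\S6]{DH}). Closed geodesics of length $l$
below a universal constant are simple, and have disjoint collars of modulus at
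least $\pi/l-1$. Any annulus in the same homotopy class has modulus at most
$\pi/l$. A short geodesic must cross $\Rhat$, so it meets its conjugate and is
equal to it. It therefore induces a split $s$, with
$\pi/l-1\le m_x(s)\le\pi/l$.

Let $Z=R_x^{-1}(x(Y))$. Cut the annulus of modulus $m_{Tx}(Q)$ along those of
its concentric circles which meet $Z$. We get at most $d|Y|+1$ annuli, whose
moduli add up to $m_{Tx}(Q)$. Discard those of modulus below a large universal
constant. Each remaining annulus $A$ is homotopic in $\Chat\smallsetminus Z$ to
a short geodesic, of length $l$ say, and different annuli give different
geodesics. This geodesic covers a short geodesic of $\Chat\smallsetminus x(Y)$,
with some degree $k$. If $s$ is the split induced by the latter, then
$${\rm mod}\,A~\le~\pi/l~\le~\big(m_x(s)+1\big)/k~,$$
and $1/k$ is one of the terms of $w_1(s,Q)$. Summing gives \eqref{E-pull}.

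The same argument, with the identity in place of $R_x$, bounds $m_x(Q)$ from
above as in \eqref{E-add}. Conversely, the splits with large $m_x(s)$ which
separate $Q$ have disjoint nested collars, of moduli at least $m_x(s)-1$. By the
inequalities of Gr\"otzsch and Teichm\"uller, these moduli add up to at most
$m_x(Q)$.
\end{proof}

Let $\cQ$ be the set of pairs formed from members of $\J$, and put
$$M_\eps(\J)~=~\max_{Q\in\cQ}\,m_{x_\eps}(Q)~,$$
or zero if $\cQ$ is empty.

\begin{lem}\label{L-limit}
If $M_\eps(\J)$ stays bounded as $\eps\to0$ for every closed family $\J$, then
$(F,X)$ is realized.
\end{lem}

\begin{proof}
Along some sequence $\eps\to0$, both $x_\eps$ and $Tx_\eps$ converge to the same
$x\in\mathcal K$. Suppose that a marked arc $J$ shrinks to a point. Two of the
three normalizing points are distinct from this point, and they bound an arc
$J'$ disjoint from $J$. By \eqref{E-mod} we have $m_{x_\eps}(J,J')\to\infty$.
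This is impossible, since $J$ and $J'$ lie in a common closed family by
Lemma~\ref{L-closed}. So $x$ is a configuration, and $Tx=x$ by continuity.
\end{proof}

\begin{proof}[Proof that $\lambda<1$ is sufficient]
Fix any closed family, and write $x=x_\eps$ and $M=M_\eps(\J)$. By
Lemma~\ref{L-indep} we have $a_n\to0$. Lemmas~\ref{L-damp} and \ref{L-DH} give
\begin{equation}\label{E-sub}
m_x(Q)~\le~\sum_s w_1(s,Q)\,m_x(s)+C~.
\end{equation}
Each $s$ here is itself a pair, so we can apply \eqref{E-sub} again. Since
degrees multiply, $\sum_s w_1(s',s)\,w_n(s,Q)\le w_{n+1}(s',Q)$. By induction,
for $Q\in\cQ$,
$$m_x(Q)~\le~\sum_s w_n(s,Q)\,m_x(s)+C_n~,$$
where $s$ now ranges over the splits of $Y_n$. Each coefficient is at most
$a_n$. By Lemma~\ref{L-inv} it is zero unless $s$ separates some pair in $\cQ$.
Using \eqref{E-add}, we obtain
$$M~\le~a_n\,|\cQ|\,M+C'_n~.$$
Choose $n$ with $a_n|\cQ|\le1/2$. Then $M\le2C'_n$ for all $\eps$, and
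Lemma~\ref{L-limit} applies.
\end{proof}

\section{Curves for a Rational Map}\label{s5}

Now suppose that $(F,X)$ is realized by $R$. Lifting $\varphi$ repeatedly, we
see that the defining property holds also for $F^n$ and $R^n$. So expansiveness,
closed families and the numbers $a_n$ all carry over, and we may assume that
$F=R$. A \term{face} is a component of $\Chat\smallsetminus R^{-1}(\Rhat)$. Each
face maps conformally onto a half-plane. Since $R$ has a real critical point,
each half-plane contains faces mapping onto both half-planes.

\begin{lem}\label{L-julia}
The map $R$ has no Siegel disk or Herman ring, and every marked arc meets the
Julia set.
\end{lem}

\begin{proof}
The boundary of a rotation domain lies in the closure of the postcritical set
\cite{M2}, and hence in $\Rhat$. So the domain would contain a half-plane. But
$R^2$ is not injective on a half-plane.

It follows that all limit functions of the iterates on the Fatou set are
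constant. So the images of an arc in the Fatou set have diameters tending to
zero. For a marked arc this contradicts Lemma~\ref{L-closed}.
\end{proof}

\begin{lem}\label{L-levy}
There is an $n_0$ such that every component $\gamma'\in\cC$ of $R^{-n}(\gamma)$
has degree at least $2^{\lfloor n/n_0\rfloor}$.
\end{lem}

\begin{proof}
By Lemma~\ref{L-inv}, it suffices to rule out degree one for arbitrarily large
$n$. Suppose that $\gamma_0\to\gamma_1\to\cdots\to\gamma_n$ are curves in $\cC$,
each mapping homeomorphically to the next. For $j<n$ the upper half of
$\gamma_j$ lies in a single face. The two real points of $\gamma_n$ lie in two
components of $\Rhat\smallsetminus Y_n$. By Lemma~\ref{L-julia}, the closure of
each contains a point of the Julia set. Slide the two real points towards these
Julia points, and lift the isotopy.

In the limit we obtain an orbit segment of length $n$ for $R\times R$ in the
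following compact set $\Omega$. It consists of the pairs $(\xi,\eta)$ of real
Julia points which lie in the closure of a common face, and whose distance in
$\R/\Z$ is at least the length of the shortest member of $\J$. If $n$ can be
arbitrarily large, then $\Omega$ carries an invariant probability measure.

Let $\ch$ be the chordal distance, and $R^\#$ the norm of the derivative in the
spherical metric. For $(\xi,\eta)$ in the support of this measure, put
$$\Theta~=~R^\#(\xi)\,R^\#(\eta)\,\frac{\ch(\xi,\eta)^2}{\ch(R\xi,R\eta)^2}~.$$
We claim that $\Theta<1$. This is clear if $\xi$ or $\eta$ is critical.
Otherwise, note that $\Theta$ is unchanged by real M\"obius changes of
coordinate in the source and in the target. So we may assume that $\xi=R\xi=0$
and $\eta=R\eta=\infty$, and that the inverse $h$ of $R$ on the face maps the
upper half-plane into itself. Write $h(z)\sim az$ at $0$ and $h(z)\sim bz$ at
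$\infty$, so that $\Theta=b/a$. By Julia's lemma, $h(z)-bz$ has non-negative
imaginary part. It is not a real constant, since $h$ is not onto. Hence its
derivative $a-b$ at zero is positive. This proves the claim.

So $\int\log\Theta<0$. The distance terms cancel by invariance, and this
integral is the sum of the Lyapunov exponents of the two marginal measures. But
Przytycki \cite{P} proved that $\int\log R^\#\ge0$ for every invariant
probability measure on the Julia set of a rational map. This is a contradiction.
\end{proof}

Real curves need not have collars which avoid the postcritical set. To get
around this we show that few preimages of a fixed annulus are branched, as in
Lyubich's count of inverse branches \cite{L}. The unbranched preimages are
controlled by the following statement, which is proved in Section~\ref{s6}.

\begin{prop}\label{P-ann}
Let $R$ be a rational map of degree at least two without rotation domains. Let
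$A$ be an annulus, and $J,J'$ disjoint arcs of $\Rhat$. Let $u_n$ be the sum of
$1/k$ over those components of $R^{-n}(A)$ which are unbranched $k$-fold covers
of $A$ and separate $J$ from $J'$. Then $u_n\to0$, unless $R$ is critically
finite with orbifold of type $(2,2,2,2)$.
\end{prop}

\begin{proof}[Proof that $\lambda<1$ is necessary]
Assume that $R$ is not exceptional. Put $c_j=|S|\,2^{-\lfloor j/n_0\rfloor}$,
and choose $j_0$ with $\sum_{j>j_0}c_j\le1/2$. A curve $\gamma\in\cC$ induces a
split of $Y_{j_0}$. Let $A\supset\gamma$ be the complement in the sphere of the
two arcs of this split. Only finitely many annuli $A$ arise.

Let $\gamma'\in\cC$ be a component of $R^{-n}(\gamma)$. For $j\le n$, let $A_j$
be the component of $R^{-j}(A)$ containing $R^{n-j}(\gamma')$. Then $A_j$ misses
$S$ for $j\le j_0$. If $A_0,\ldots,A_{j-1}$ all miss $S$, then they contain no
critical values. In that case $A_j$ is an annulus which covers $A$ without
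branching. It contains exactly one component of $R^{-j}(\gamma)$, of the same
degree. There are two possibilities.

\emph{All the $A_j$ miss $S$.} The annulus $A_n$ is symmetric, so it meets
$\Rhat$ in two arcs, one through each real point of $\gamma'$. These arcs miss
$S$, so $A_n$ separates some pair in $\cQ$. By Proposition~\ref{P-ann}, the
total contribution of such $\gamma'$ is at most a number $u'_n$, independent of
$\gamma$, which tends to zero.

\emph{There is a first $j>j_0$ for which $A_j$ meets $S$.} Distinct components
of $R^{-j}(A)$ are disjoint. So for each $j$ there are at most $|S|$
possibilities for the curve $R^{n-j}(\gamma')$. Each belongs to $\cC$, and so
has degree at least $2^{\lfloor j/n_0\rfloor}$ over $\gamma$. The total
contribution for this $j$ is at most $c_ja_{n-j}$.

Altogether,
$$a_n~\le~u'_n+\sum_{j=j_0+1}^n c_j\,a_{n-j}~.$$
This shows first that the $a_n$ are bounded, and then that
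$\limsup a_n\le\frac12\limsup a_n$. Hence $a_n\to0$.
\end{proof}

\section{The Exceptional Case}\label{s6}

It remains to prove Proposition~\ref{P-ann}. For invariant multicurves avoiding
the closure of the postcritical set, the corresponding statement is due to
McMullen \cite[Theorem~B.4]{Mc}. Our last two steps adapt his treatment of
invariant line fields \cite[Theorem~3.17]{Mc}.

\begin{proof}[Proof of Proposition~\ref{P-ann}]
Suppose that $u_n\ge c>0$ along a subsequence. We consider only these $n$.

\medskip
\textbf{Step 1. A limit potential.} Let $t$ be the height function on $A$,
viewed as a flat cylinder. Let $\tau$ be a smooth function of $t$, equal to $0$
near one end and to $1$ near the other, with Dirichlet energy $e$. Consider a
component $A'$ of degree $k$ which is counted in $u_n$. One of the functions
$\tau\circ R^n$ and $1-\tau\circ R^n$ extends from $A'$, by constants, to a
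function $\tau_{A'}$ on the sphere which is $0$ on $J$ and $1$ on $J'$. Its
energy is $ke$. Put
$$U_n~=~\frac1{u_n}\sum_{A'}\frac{\tau_{A'}}{k}~.$$
Then $0\le U_n\le1$, with $U_n=0$ on $J$ and $U_n=1$ on $J'$. The energy of
$U_n$ is $e/u_n\le e/c$. Passing to a subsequence, $U_n$ converges weakly in the
Sobolev space $W^{1,2}$, and strongly in $L^2$, to a function $U$. Traces on
arcs converge as well, so $U$ is not constant. Thus $E=\{dU\ne0\}$ has positive
area. Almost every point of $E$ lies in the support of $dU_n$ for infinitely
many $n$.

\medskip
\textbf{Step 2. Parallel gradients.} Let $\chi_1,\chi_2$ be two univalent
inverse branches of the same iterate $R^k$, defined on a disk. For $n\ge k$,
each form $d(U_n\circ\chi_i)$ is at every point either zero or a multiple of
$d(t\circ R^{n-k})$. So the wedge product of these two forms vanishes. Wedge
products pass to the limit, since
$\int\phi\,df\wedge dg=-\int f\,d\phi\wedge dg$ for every test function $\phi$.
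Hence
\begin{equation}\label{E-par}
d(U\circ\chi_1)\wedge d(U\circ\chi_2)~=~0\qquad\mbox{almost everywhere.}
\end{equation}

\textbf{Step 3. Blowing up.} Let $z$ lie in the support of $dU_{n_j}$ for a
sequence $n_j\to\infty$. We may assume that $R^{n_j}(z)$ converges to a point
$w\in A$. Choose a small disk $B$ about $w$. On a fixed neighborhood of
$\overline B$ there are univalent inverse branches $\psi_j$ of $R^{n_j}$, sending
$R^{n_j}(z)$ to $z$. They omit $J$, so they form a normal family. A non-constant
limit would give a non-constant limit of iterates near $z$, and hence a rotation
domain. So $r_j=|\psi'_j(w)|$ tends to zero, and $z$ is in the Julia set. In
particular almost all of $E$ is in the Julia set.

Now choose such a point $z\ne\infty$ in $E$ which is a density point of $E$ and
an $L^2$ Lebesgue point of $dU$. By Koebe's theorem we may assume that
$(\psi_j-z)/r_j$ converges to a univalent map. Then $d(U\circ\psi_j)/r_j$
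converges in $L^2(B)$ to $dH$, where $H$ is a harmonic function without critical
points. By density, the Julia set has full measure in $B$. So it contains $B$,
and is the whole sphere. Hence $R^s(B)=\Chat$ for all large $s$.

Let $\phi_1,\phi_2$ be two inverse branches of $R^s$, mapping some disk into
$B$. Apply \eqref{E-par} to $\chi_i=\psi_j\circ\phi_i$, divide by $r_j^2$, and
let $j\to\infty$. We get $d(H\circ\phi_1)\wedge d(H\circ\phi_2)=0$. Therefore,
for large $s$, the line field $\ker dH$ on $B$ pushes forward under $R^s$ to a
well defined smooth line field $\eta_s$ on the sphere, with finitely many points
removed.

\medskip
\textbf{Step 4. Counting singularities.} Suppose that $R^s$ has local degree
$\ell$ at $b\in B$. Near $b$, the field $\ker dH$ is invariant under the local
deck group. So the line at $b$ is preserved by a rotation of order $\ell$, and
$\ell\le2$. The index of $\eta_s$ at $R^s(b)$ is $0$ if $\ell=1$, and $1/2$ if
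$\ell=2$. By the Poincar\'e--Hopf theorem, $\eta_s$ has exactly four points of
non-zero index.

Let $y$ be a critical point of some iterate $R^m$, and write $y=R^s(b)$ with
$b\in B$. Then $R^{s+m}$ is critical at $b$. So $R^m$ has local degree exactly
two at $y$, and $R^m(y)$ is one of the four singular points of $\eta_{s+m}$.
Thus every iterate has at most four critical values, and only simple critical
points. These sets of critical values increase to the postcritical set $P$.
Hence $|P|\le4$, and the orbifold has weight two at each point of $P$. Its Euler
characteristic $2-|P|/2$ cannot be positive \cite{DH}, so $|P|=4$.
\end{proof}

This completes the proof of Theorem~\ref{T-main}.

\section{Degree Two}\label{s7}

Now let $d=2$. There are two laps. A real curve which separates the two critical
values has a single preimage, of degree two. Any other real curve has two
preimages of degree one. By a \term{Levy chain} of length $n$ we mean a curve in
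$\cC$ which is a component of degree one of $F^{-n}(\gamma)$, for some real
curve $\gamma$. Its two real points then visit the same lap at each of the first
$n$ steps.

\begin{theo}\label{T-two}
An expansive combinatorics of degree two, finite or infinite, is realized if and
only if, for every closed family, the lengths of Levy chains are bounded.
\end{theo}

There is no exceptional case here. For critically finite maps, real or not, the
corresponding theorem is due to Rees, Shishikura and Tan Lei (see \cite{T}). The
proof below replaces their innermost disks by a notion of depth.

\begin{proof}
Necessity is Lemma~\ref{L-levy}. Conversely, suppose that $(F,X)$ is not
realized. By Lemma~\ref{L-limit} there is a closed family with
$M_\eps=M_\eps(\J)\to\infty$ along some sequence. We will find arbitrarily long
Levy chains.

\medskip
\textbf{Step 1. A measure on leaves.} A \emph{leaf} is a partition of
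$\bigcup Y_n$ into two parts, again called sides, whose restriction to each
$Y_n$ is induced by a curve in $\cC$. The leaves form a compact space. Preimages
of a leaf, with their degrees, are defined by pulling back these curves; we keep
only the preimages which are again leaves.

For each split $s$ of each $Y_n$ which is induced by a curve in $\cC$, let
$\nu(s)=\lim m_{x_\eps}(s)/M_\eps$, along a common subsequence. By
\eqref{E-add}, these numbers define a finite non-zero measure $\nu$ on the space
of leaves. Let $\Lambda$ be its support. Short geodesics are disjoint, so two
leaves of $\Lambda$ never cross. By \eqref{E-sub},
\begin{equation}\label{E-nu}
\nu(E)~\le~\int\sum_{\gamma'\in E}\frac1{\deg\gamma'}\;d\nu(\gamma)
\end{equation}
for every Borel set $E$, where $\gamma'$ ranges over the preimages of $\gamma$.

\medskip
\textbf{Step 2. Depth.} For a side $D$ of a leaf of $\Lambda$, define
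$$\dep(D)~=~\max_{J\in\J,\ J\subset D}\
\nu\{\mbox{leaves having a side $D_1$ with }J\subset D_1\subsetneq D\}~.$$
Suppose that $D$ contains at most one critical value, and pulls back to a side
$D'$ of a leaf of $\Lambda$. We claim that $\dep(D')\le\dep(D)$.

Fix a member $J\subset D'$. Suppose that $\gamma_1\in\Lambda$ has a preimage with
a side $D_1'$ such that $J\subset D_1'\subsetneq D'$. Represent $\gamma_1$ and
the boundary of $D$ by disjoint curves, relative to a large $Y_n$. The preimage
must lie inside the disk $D'$, so $\gamma_1$ lies inside $D$. It bounds a side
$D_1\subsetneq D$, and $D'_1$ is the component of $F^{-1}(D_1)$ containing $J$.
Thus $\gamma_1$ has only one such preimage, and $D_1\supset F(J)$. The claim now
follows from \eqref{E-nu} and (ii).

Let $t^*\le\infty$ be the infimum of the depths of sides containing both
critical values. Call a side \emph{shallow} if its depth is less than $t^*$, and
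call a leaf of $\Lambda$ shallow if it has such a side. A shallow side contains
at most one critical value. So by the claim, shallow sides pull back to shallow
sides within $\Lambda$.

If almost every leaf were shallow, then all the iterated preimages in $\Lambda$
of almost every leaf would be disk-like. Iterating \eqref{E-nu} and using
Lemma~\ref{L-disk}, we would get $\nu(\Lambda)\le b_n\,\nu(\Lambda)$ for all
$n$, which is absurd. So $t^*<\infty$, and the restriction $\nu'$ of $\nu$ to the
leaves which are not shallow is non-zero. It again satisfies \eqref{E-nu}, since
preimages in $\Lambda$ of shallow leaves are shallow.

\medskip
\textbf{Step 3. Degree one.} Let $\Sigma\subset\Lambda$ be the set of leaves
which separate the critical values and are not shallow. Let $D$ be any side
containing both critical values. Each leaf of $\Sigma$ has a side strictly
inside $D$, containing one critical value. These sides form two nested families,
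one for each critical value, and one family has measure at least
$\nu(\Sigma)/2$. Each side in it has depth at least $t^*$. Hence
$\dep(D)\ge t^*+\nu(\Sigma)/2$. Taking the infimum over $D$, we find that
$\nu(\Sigma)=0$.

Thus $\nu'$-almost every leaf has only preimages of degree one. Iterating
\eqref{E-nu} for $\nu'$ now produces Levy chains of every length.
\end{proof}

\begin{coro}
Suppose that $d=2$, and that at most one critical point lies in the interior of
the arc $I=F(\Rhat)$. Then every expansive combinatorics $(F,X)$, finite or
infinite, is realized.
\end{coro}

For finite $X$ this includes the conjecture of \cite{BMS} on minimal unimodal
combinatorics, which was proved there except in the totally non-hyperbolic case.

\begin{proof}
Let $\gamma_0\to\cdots\to\gamma_n$ be a Levy chain. For $j<n$, the real points of
$\gamma_j$ bound an arc $K_j$ in the interior of one lap. Its image is the arc of
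$I$ joining the real points of $\gamma_{j+1}$. By hypothesis, the interior of
each lap meets $I$ in a connected set. So $F(K_j)=K_{j+1}$ for $j<n-1$. Now
$K_0$ contains a member of $\J$, whose first $n-1$ images therefore contain no
critical point. By expansiveness, $n$ is bounded.
\end{proof}

\begin{ex}
Consider the shape $+-+$, where $I$ meets the increasing lap in two intervals.
Suppose that $F$ interchanges two points $\xi,\eta\notin X$, one in each of these
intervals. A real curve through $\xi$ and $\eta$ has a preimage of degree one
through the same two points. One side contains the decreasing lap, and the other
contains the gap between the critical values. So there are Levy chains of every
length, and the combinatorics is obstructed. For finite $X$ this is the period
two Levy cycle of \cite{BMS}. For infinite $X$ the critical orbits may
accumulate at $\xi$ and $\eta$. This is why real curves must be allowed to meet
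the closure of $X$.
\end{ex}

\begin{thebibliography}{FMSV}
\bibitem[A]{A} L.~Ahlfors, \emph{Conformal Invariants}, McGraw-Hill, 1973.

\bibitem[BMS]{BMS} A.~Bonifant, J.~Milnor and S.~Sutherland, The W.~Thurston
algorithm for real quadratic rational maps, arXiv:2009.10147.

\bibitem[CvS]{CvS} T.~Clark and S.~van Strien, Quasisymmetric rigidity in
one-dimensional dynamics, arXiv:1805.09284.

\bibitem[CT1]{CT1} G.~Cui and Tan Lei, A characterization of hyperbolic rational
maps, \emph{Invent. Math.} \textbf{183} (2011).

\bibitem[CT2]{CT2} G.~Cui and Tan Lei, Hyperbolic-parabolic deformations of
rational maps, \emph{Sci. China Math.} \textbf{61} (2018).

\bibitem[DH]{DH} A.~Douady and J.~Hubbard, A proof of Thurston's topological
characterization of rational functions, \emph{Acta Math.} \textbf{171} (1993).

\bibitem[FMSV]{FMSV} E.~de Faria, W.~de Melo, P.~Salom\~ao and E.~Vargas,
Blaschke-type models for multimodal circle maps, arXiv:2605.05823.

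\bibitem[L]{L} M.~Lyubich, Entropy properties of rational endomorphisms of the
Riemann sphere, \emph{Ergodic Theory Dynam. Systems} \textbf{3} (1983).

\bibitem[Mc]{Mc} C.~McMullen, \emph{Complex Dynamics and Renormalization},
Princeton Univ. Press, 1994.

\bibitem[MvS]{MvS} W.~de Melo and S.~van Strien, \emph{One-Dimensional
Dynamics}, Springer, 1993.

\bibitem[M1]{M1} J.~Milnor, Thurston's algorithm without critical finiteness, in
\emph{Problems in Holomorphic Dynamics} (B.~Bielefeld and M.~Lyubich, eds.),
arXiv:math/9205209.

\bibitem[M2]{M2} J.~Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed.,
Princeton Univ. Press, 2006.

\bibitem[P]{P} F.~Przytycki, Lyapunov characteristic exponents are nonnegative,
\emph{Proc. Amer. Math. Soc.} \textbf{119} (1993).

\bibitem[Sh]{Sh} W.~Shen, On the measurable dynamics of real rational functions,
\emph{Ergodic Theory Dynam. Systems} \textbf{23} (2003).

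\bibitem[vS]{vS} S.~van Strien, Thurston algorithm for real entire maps:
existence and uniqueness, arXiv:2611.07818.

\bibitem[T]{T} Tan Lei, Matings of quadratic polynomials, \emph{Ergodic Theory
Dynam. Systems} \textbf{12} (1992).

\bibitem[Z]{Z} G.~Zhang, Dynamics of Siegel rational maps with prescribed
combinatorics, preprint, 2008.

\bibitem[ZJ]{ZJ} G.~Zhang and Y.~Jiang, Combinatorial characterization of
sub-hyperbolic rational maps, \emph{Adv. Math.} \textbf{221} (2009).
\end{thebibliography}

\end{document}
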